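\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Fbar}{\overline{\mathbb F}}

\title{Affine subvarieties and complete curves\\ in the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed subvariety of $M_g$ of dimension at least $2g$ is
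swept out by surfaces that are compact up to finitely many points. In
characteristic large with respect to its degree, it is swept out by complete
curves. The bound $2g$ is sharp, and the largest closed affine subvarieties of
the complex moduli space have dimension exactly $2g-1$. The proof determines
the signs of certain Hodge integrals over arbitrary subvarieties. It also shows
that $\lambda_g\lambda_{g-1}$ is strictly positive on every subvariety of
codimension at most $g-2$.
\end{abstract}

\tableofcontents

\section{The question, conventions, and main theorems}\label{sec:statement}

Fix $g\ge3$. The ground field is $\CC$ unless another one is named. Varieties
are irreducible and subvarieties are closed. Write $M_g\subset\overline M_g$ for
the coarse moduli spaces of smooth and stable curves, and $\Mbar_{g,n}$ for the
moduli stacks. Let $\EE$ be the Hodge bundle, $\lambda_j=c_j(\EE)$, and let
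$\delta$ be the total boundary class of $\Mbar_g$. Kappa classes are those of
\cite{AC}. We put $\kappa=\kappa_1$, so that on $\Mbar_g$
\begin{equation}\label{eq:noether}
  \delta=12\lambda_1-\kappa .
\end{equation}

Diaz \cite{Diaz} proved that a complete subvariety of $M_g$ has dimension at
most $g-2$, and Looijenga \cite{Looijenga} extended this to all
characteristics. Faber \cite{Faber} observed that $\lambda_g\lambda_{g-1}$
vanishes on the boundary and pairs nontrivially with tautological classes of
degree $g-2$. Numerically, then, $M_g$ behaves as if Diaz's bound were attained.
The known complete subvarieties, however, have dimension only logarithmic in
$g$; see \cite{Choi}.

A complete $(g-2)$-fold would cut out a complete curve on each subvariety of
codimension at most $g-3$ that it meets. This leads to a counterpart of Diaz's
problem: \emph{how large can a subvariety of $M_g$ be if it is affine, or if it
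contains no complete curve?} The hyperelliptic locus is affine of dimension
$2g-1$, that is, of codimension $g-2$. We show that it is extremal.

\begin{theorem}\label{thm:complex}
Let $V\subset M_g$ be a subvariety of dimension at least $2g$. Every finite
subset of $V$ lies on a closed irreducible surface $S\subset V$ whose
normalization is the complement of finitely many points in a normal compact
complex surface.

Consequently every holomorphic function on $V$ is constant. The largest
dimension of an affine, or Stein, subvariety of $M_g$ is exactly $2g-1$.
\end{theorem}

For the next statement, fix a projective embedding of $\overline M_g$ over
$\ZZ$. The degree of a subvariety of $M_g$ means the degree of its closure.

\begin{theorem}\label{thm:charp}
For every $d$ there is $p_0=p_0(g,d)$ with the following property. Let $p>p_0$,
and let $V\subset M_g\otimes\Fbar_p$ be a subvariety of dimension at least $2g$
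and degree at most $d$. Then every finite set $\Sigma$ of closed points of $V$
lies on an irreducible complete curve in $V$. The curve can be chosen to avoid
any given closed subset of $V$ that has codimension at least two and is disjoint
from $\Sigma$.
\end{theorem}

The same method extends Faber's nonvanishing from $M_g$ to its subvarieties.

\begin{theorem}\label{thm:positive}
Let $V\subset M_g$ be a subvariety of codimension $c\le g-2$, with closure
$\overline V\subset\overline M_g$. For all $a_1,\ldots,a_m\ge0$ with
$\sum a_j=g-2-c$,
\[
  \int_{\overline V}\lambda_g\lambda_{g-1}\,\kappa_{a_1}\cdots\kappa_{a_m}>0 .
\]
\end{theorem}

No smoothness or genericity is assumed of $V$. The hyperelliptic locus shows
that $2g$ cannot be lowered in the first two theorems. We do not obtain complete
curves in characteristic zero, we give no value for $p_0$, and we do not decide
whether Diaz's bound is attained.

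The first two theorems are classical when the boundary of $V$ in the Satake
compactification has codimension at least two, as it does for $V=M_g$; see
\cite{Oort}. This hypothesis fails for natural subvarieties, such as the
trigonal locus in genus $g\ge5$. Zaal \cite{Zaal} and Choi \cite{Choi} built
complete families in positive characteristic from Keel's semiampleness theorem
\cite{Keel}, and the idea of exploiting contractions special to characteristic
$p$ comes from their work. Negative curves are used to study holomorphic
functions on configuration spaces in \cite{Conf}.

Our starting point is the paper of Liu and Xu \cite{LX}, who derive inequalities
between Hodge integrals from the nefness of $\EE$. Hashemi \cite{Hashemi}
determined which monomials in psi, kappa and lambda classes have positive
integral over the whole of $\Mbar_{g,n}$. Here we integrate over arbitrary
subvarieties. Chern forms of $\EE$ were applied to complete subvarieties of
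$A_g$ by Keel and Sadun \cite{KS}. Rank computations for multiplication maps
along subvarieties go back to Colombo--Pirola \cite{CP} and Izadi \cite{Izadi}.

The new ingredients are the rank-drop lemma of Section~\ref{sec:drop} and the
boundary inequality of Section~\ref{sec:sign}. Together they show that suitable
complete intersection surfaces in the projective bundle $\PP(\EE\oplus\EE)$ meet
the boundary in a negative definite curve.

\section{Nef classes and the quoted theorems}\label{sec:quoted}

\subsection{Nef classes}

The class $\kappa$ is ample on $\Mbar_{g,n}$ \cite{Cornalba}, the psi classes
are nef \cite[Chapter XIV]{ACG}, and $\EE$ is a nef vector bundle
\cite[Proposition 4.4]{LX}. The class $\kappa$ is additive under clutching, and
the map $\pi:\Mbar_{h,j}\to\Mbar_{h,j-1}$ satisfies
\begin{equation}\label{eq:forget}
  \kappa=\pi^*\kappa+\psi_j ;
\end{equation}
see \cite{AC}. The stack $\Mbar_g$ has a finite cover by a projective scheme
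\cite[Theorem 7.4.2]{ACV}. Hence each $\overline V$ has a finite cover by a
projective variety carrying a family of stable curves. Signs of intersection
numbers may be computed on this cover, or on any generically finite cover of it.

Throughout the paper we put
\[
  F=\EE\oplus\EE .
\]
Let $\varpi:\PP(F)\to\Mbar_g$ be the bundle of one-dimensional quotients. Its
tautological class $\xi$ is nef. Mumford's relation $c(\EE)c(\EE^\vee)=1$
\cite{Mumford} gives $c(F^\vee)^{-1}=c(F)$, and therefore
\begin{equation}\label{eq:push}
  \varpi_*\xi^{2g-1+j}=c_j(F),\qquad c_{2g-1}(F)=2\lambda_g\lambda_{g-1}.
\end{equation}

The next lemma is a standard consequence of the Hodge index theorem; compare
\cite{Szpiro}. We include the short proof.

\begin{lemma}\label{lem:section}
Let $h\ge2$. Let $P$ be a projective variety with a morphism to $\Mbar_{h,1}$
whose image meets $\mathcal M_{h,1}$, and let $\bar\kappa$ be the pullback of
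$\kappa$ from $\Mbar_h$. If $\gamma$ is a product of $\dim P-1$ nef divisor
classes, then
\[
  \gamma\cdot\bar\kappa\le4h(h-1)\,\gamma\cdot\psi_1 .
\]
\end{lemma}

\begin{proof}
By continuity and homogeneity we may take the factors of $\gamma$ very ample.
Then $\gamma$ is the class of an irreducible curve whose general point
parametrizes a smooth curve. Normalize it, and take the minimal regular model of
the resulting family. Let $K$ be its relative canonical class and $\sigma$ the
section given by the marking. Then $K^2=\gamma\cdot\bar\kappa$ and
$K\cdot\sigma=-\sigma^2=\gamma\cdot\psi_1$. The class $K-(2h-2)\sigma$ has degree
zero on the fibers, so its square is at most zero. This is the asserted
inequality.
\end{proof}

\subsection{Hodge metrics and contractions}

We quote the following from \cite[Corollary 5.23]{CKS} and
\cite[Section 5]{Kollar}.

\begin{theorem}[Cattani--Kaplan--Schmid, Koll\'ar]\label{thm:CKS}
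Let $B$ be smooth and projective, and let $B^\circ$ be the complement of a normal
crossing divisor. Consider a polarized integral variation of Hodge structure on
$B^\circ$ with unipotent local monodromy. The Chern forms of its Hodge bundles,
taken with the Hodge metric, are locally integrable on $B$. They define closed
currents that represent the Chern classes of the canonical extensions.
\end{theorem}

The two parts of the next theorem are due to Grauert \cite{Grauert} and Artin
\cite[Theorem 2.9]{Artin}.

\begin{theorem}[Grauert, Artin]\label{thm:contract}
Let $\Gamma$ be a curve in the smooth locus of a normal projective surface, and
suppose that the intersection matrix of its components is negative definite.
Over $\CC$, the connected components of $\Gamma$ can be contracted to points of a
normal compact complex surface. Over $\Fbar_p$, they can be contracted to points
of a normal projective surface.
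\end{theorem}

\section{The rank of a family and its Chern classes}\label{sec:rank}

Let $B$ be a variety carrying a family of stable curves. Over a smooth dense open
subset $B^\circ$ the topological type of the fibers is constant. The Jacobians of
the normalized fibers then form a family of principally polarized abelian
varieties, of some dimension $a\le g$. Let $\EE'$ be its Hodge bundle and $\tau$
a local period matrix.

\begin{definition}\label{def:rank}
For $b\in B^\circ$ and $u,w\in\CC^a$, let $\Omega_b(u,w)\subset T_b^*B$ be the
span of the $2a$ entries of $(d\tau)u$ and $(d\tau)w$. The \emph{rank} $r(B)$ is
the largest dimension of $\Omega_b(u,w)$.
\end{definition}

Intrinsically, let $\mu:\operatorname{Sym}^2\EE'_b\to T_b^*B$ be the
codifferential of the period map. If $u,w$ are the coordinates of
$\omega_1,\omega_2\in\EE'_b$, then
\begin{equation}\label{eq:intrinsic}
  \Omega_b(u,w)=\mu(\omega_1\EE'_b+\omega_2\EE'_b).
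\end{equation}
By analyticity the largest dimension is attained for general $(b,u,w)$. It is
unchanged by generically finite base change. The symmetry of $\tau$ gives the
relation $w^T(d\tau)u=u^T(d\tau)w$, so
\begin{equation}\label{eq:rank-bound}
  r(B)\le2g-1 .
\end{equation}

The next proposition combines Theorem~\ref{thm:CKS} with Griffiths's curvature
formula \cite{Griffiths}.

\begin{proposition}\label{prop:chern}
Let $B$ be smooth and projective of dimension $m$, and put $r=r(B)$. Then
$c_j(F)=0$ in $H^{2j}(B,\QQ)$ for $j>r$. If $A$ is the pullback of an ample class
under a generically finite morphism, then $\int_Bc_r(F)A^{m-r}>0$.
\end{proposition}

\begin{proof}
Both assertions may be checked on a smooth generically finite cover. We may thus
assume that $B\setminus B^\circ$ is a normal crossing divisor, and that the
family is glued from generically smooth families of stable pointed curves, one
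for each vertex $v$ of the generic dual graph. Then $\EE$ is an extension of a
trivial bundle by $\bigoplus_v\EE_v$; see the proof of
\cite[Proposition 4.4]{LX}. The local monodromies are unipotent, and
$\bigoplus_v\EE_v$ is the canonical extension of $\EE'$. By
Theorem~\ref{thm:CKS}, the class $c_j(F)$ is represented by the $j$th Chern form
$\varphi_j$ of $\EE'\oplus\EE'$ on $B^\circ$.

Fix $b\in B^\circ$ and a unitary basis $(e_\alpha)$ of $\EE'_b$. Let $\theta$ be
the block diagonal matrix of $(1,0)$-forms whose two blocks equal
$(\mu(e_\alpha e_\beta))$. Up to a positive constant and transposition, the
curvature matrix of $\EE'\oplus\EE'$ is
\[
  \Theta_{\alpha\beta}=\sum_\nu\theta_{\alpha\nu}\wedge\overline{\theta_{\beta\nu}}.
\]
For $z\in\CC^{2a}$ put $\eta_\alpha(z)=\sum_\nu\theta_{\alpha\nu}z_\nu$, and let
$d\mathfrak m$ be the standard complex Gaussian measure. For an index set $I$,
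\[
  \det\bigl(i\Theta_{\alpha\beta}\bigr)_{\alpha,\beta\in I}
  =\int_{\CC^{2a}}\bigwedge_{\alpha\in I}
     \bigl(i\,\eta_\alpha(z)\wedge\overline{\eta_\alpha(z)}\bigr)\,d\mathfrak m(z).
\]
Indeed, Wick's formula expands the integral as a sum over permutations of $I$,
and reordering the one-forms $\overline{\eta_\alpha}$ produces the sign of the
permutation.

The form $\varphi_j$ is a positive multiple of the sum of these minors over
$|I|=j$. It is therefore a strongly positive form, and it is nonzero at $b$
exactly when, for some $z$, there are $j$ independent forms among the
$\eta_\alpha(z)$. By \eqref{eq:intrinsic}, the span of the $\eta_\alpha(z)$ is the
space $\Omega_b$ attached to the two halves of $z$. Hence $\varphi_j=0$ for
$j>r$, while $\varphi_r$ is nonzero on a dense open set. Finally, $A$ is
represented by a semipositive form that is K\"ahler on a dense open set. The
integral of its $(m-r)$th power against $\varphi_r$ is positive.
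\end{proof}

We next compute the rank of a large subvariety, using two classical facts about
canonical curves from \cite[Chapter III]{ACGH}.

\begin{lemma}\label{lem:full}
If $V\subset M_g$ has codimension $c\le g-2$, then a family of curves generically
finite over $V$ has rank $2g-1$.
\end{lemma}

\begin{proof}
Let $C$ be a general point of $V$. A smooth branch of $V$ in the deformation
space of $C$ has cotangent space $H^0(2K_C)/N$, where $\dim N=c$. The map $\mu$
is multiplication of differentials followed by the quotient map.

Suppose first that $C$ is not hyperelliptic. Let $G$ be a general effective
divisor of degree $g-2$. Since $\dim N\le g-2$, we have $N\cap H^0(2K_C-G)=0$. By
the general position theorem, $|K_C-G|$ is a base-point-free pencil. Let
$\omega_1,\omega_2$ span it. The base-point-free pencil trick identifies the
kernel of
\[
  \langle\omega_1,\omega_2\rangle\otimes H^0(K_C)\longrightarrow H^0(2K_C-G)
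\]
with $H^0(G)$, which has dimension one. The image therefore has dimension $2g-1$,
and it injects into $H^0(2K_C)/N$.

If $C$ is hyperelliptic, then $V$ is the whole hyperelliptic locus, for reasons
of dimension. In this case $H^0(K_C)$ is the space of binary forms of degree
$g-1$, the cotangent space is the space of binary forms of degree $2g-2$, and
$\mu$ is multiplication. The pair $x^{g-1},y^{g-1}$ gives the whole cotangent
space, which has dimension $2g-1$.
\end{proof}

\section{The rank-drop lemma}\label{sec:drop}

The following lemma is proved here. Its only input is the classical description
of period matrices near a stable curve; see \cite{Namikawa}.

\begin{lemma}\label{lem:drop}
Let $B$ be a smooth variety carrying finitely many generically smooth families of
stable curves $C_v$. Assume that each is either unpointed of genus at least two,
or one-pointed of genus one. Let $B'\subset B$ be a prime divisor over which some
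$C_v$ is singular. Define $r(B)$ and $r(B')$ using the product of the Jacobians
of all the normalized fibers. Then
\[
  r(B')<r(B).
\]
\end{lemma}

\begin{proof}
Put $r'=r(B')$, and let $a$ be the sum of the genera. Work near a general point
$b$ of $B'$, with local equation $q=0$ for $B'$. The fibers over $q\ne0$ are
smooth. We shall find $u,w\in\CC^a$ and linear combinations
$\eta_0,\ldots,\eta_{r'}$ of the entries of $(d\tau)u$ and $(d\tau)w$ whose wedge
product is not identically zero. This gives $r(B)\ge r'+1$.

\emph{Case 1: some fiber over $b$ has a nonseparating node.} Let $t\ge1$ be the
total toric rank. In a suitable symplectic basis,
\[
  \tau=\frac{\log q}{2\pi i}\begin{pmatrix}Q&0\\0&0\end{pmatrix}
       +\begin{pmatrix}\alpha&\beta\\ \beta^T&\tau'\end{pmatrix}.
\]
Here $Q$ is a constant positive definite $t\times t$ matrix, and
$\alpha,\beta,\tau'$ are holomorphic near $b$. The restriction of $\tau'$ to $B'$
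is the period matrix of the normalized fibers.

Choose $u',w'\in\CC^{a-t}$ so that $r'$ entries of $(d\tau')u'$ and $(d\tau')w'$
are independent on $T_bB'$. Put $u=(u_0,u')$ and $w=(0,w')$, with $u_0\ne0$
small. Let $\eta_1,\ldots,\eta_{r'}$ be the corresponding entries of $(d\tau)u$
and $(d\tau)w$. They are holomorphic near $b$. They differ from the chosen
entries only by components of $(d\beta^T)u_0$, so they remain independent on
$T_bB'$.

Since $Qu_0\ne0$, one of the first $t$ entries of $(d\tau)u$ has the form
\[
  \eta_0=c\,\frac{dq}{q}+(\text{holomorphic}),\qquad c\ne0 .
\]
The holomorphic form $q\,\eta_0\wedge\eta_1\wedge\cdots\wedge\eta_{r'}$ equals
$c\,dq\wedge\eta_1\wedge\cdots\wedge\eta_{r'}\ne0$ at $b$.

\emph{Case 2: all fibers over $b$ are of compact type.} Now $\tau$ is holomorphic
near $b$, and its restriction to $B'$ computes $r'$. Some $C_v$ has a node
separating it into two curves of positive genus. Take the homology of one of them
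as the first block of a symplectic basis. Then
\[
  \tau=\begin{pmatrix}\tau_1&\beta\\ \beta^T&\tau_2\end{pmatrix},
  \qquad \beta|_{B'}=0 .
\]
The Jacobian of a smooth curve is not a product of principally polarized abelian
varieties, so $\beta$ is not identically zero. Write $\beta=q^k\beta_0$, where
$k\ge1$ and $\beta_0$ does not vanish identically on $B'$. After moving $b$ we
may assume $\beta_0(b)\ne0$.

Write $u=(u_1,u_2)$ and $w=(w_1,w_2)$, and use a subscript $1$ for the first
block of a vector. Put
\[
  \eta_0=w_1^T\bigl((d\tau)u\bigr)_1-u_1^T\bigl((d\tau)w\bigr)_1 .
\]
The terms involving $d\tau_1$ cancel by symmetry. Hence
\[
  \eta_0=d(q^k\rho),\qquad \rho=w_1^T\beta_0u_2-u_1^T\beta_0w_2 .
\]
For general $u,w$ we have $\rho(b)\ne0$, and there are $r'$ entries
$\eta_1,\ldots,\eta_{r'}$ of $(d\tau)u$ and $(d\tau)w$ that are independent on
$T_bB'$. The holomorphic form
$q^{1-k}\eta_0\wedge\eta_1\wedge\cdots\wedge\eta_{r'}$ equals
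$k\rho(b)\,dq\wedge\eta_1\wedge\cdots\wedge\eta_{r'}\ne0$ at $b$.
\end{proof}

\section{The sign of the boundary class}\label{sec:sign}

The normal bundle of a boundary stratum is negative, but $\delta$ also receives
positive contributions from deeper strata. The next proposition shows that the
last nonzero Chern class of $F$ removes enough of them to leave a negative total.

\begin{proposition}\label{prop:sign}
Let $B$ be a projective variety of dimension $m$ carrying a family of singular
stable curves of genus $g$, with finite moduli map. If $r=r(B)\le m-1$, then
\[
  \int_B\delta\,c_r(F)\,\kappa^{m-1-r}<0 .
\]
\end{proposition}

\begin{proof}
Replace $B$ by a smooth projective generically finite cover on which the family
is glued from generically smooth families in $\Mbar_{g_v,n_v}$. The dual graph is
connected and has an edge, so every $n_v\ge1$. Consider the product of nef
classes
\[
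  \gamma=\xi^{2g-1+r}\kappa^{m-1-r}\qquad\text{on }\PP(F|_B).
\]
By \eqref{eq:push}, the integral to be estimated is $\gamma\cdot\delta$.
Proposition~\ref{prop:chern} gives $\gamma\cdot\kappa>0$.

Let $\kappa^v$ and $\lambda^v$ be the pullbacks of $\kappa$ and $\lambda_1$ from
$\Mbar_{g_v,n_v}$. Define $\bar\kappa^v$ and $\bar\delta^v$ as follows.
\begin{itemize}
\item If $g_v\ge2$, they are the pullbacks of $\kappa$ and $\delta$ from
$\Mbar_{g_v}$.
\item If $g_v=1$, then $\bar\kappa^v=0$, and $\bar\delta^v$ is the pullback of
the boundary of $\Mbar_{1,1}$.
\item If $g_v=0$, both are zero.
\end{itemize}
In each case $12\lambda^v=\bar\kappa^v+\bar\delta^v$. The classes $\kappa$ and
$\lambda_1$ are additive under clutching, so \eqref{eq:noether} becomes
\begin{equation}\label{eq:split}
  -\delta=\sum_v(\kappa^v-\bar\kappa^v)-\sum_v\bar\delta^v .
\end{equation}

The class $\bar\delta^v$ is represented by an effective divisor on $B$. Apply
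Lemma~\ref{lem:drop} to the vertex families of positive genus, with the markings
forgotten, except for one marking in genus one. It shows that every component
$B'$ of this divisor has $r(B')<r$. By Proposition~\ref{prop:chern}, the class
$c_r(F)$ vanishes on a resolution of $B'$. Therefore
\begin{equation}\label{eq:no-deeper}
  \gamma\cdot\bar\delta^v=0\qquad\text{for all }v .
\end{equation}

Suppose $g_v\ge2$. By \eqref{eq:forget}, the class $\kappa^v-\bar\kappa^v$ is the
sum over $1\le j\le n_v$ of the pullbacks of $\psi_j$ from $\Mbar_{g_v,j}$. All
these terms are nef. Lemma~\ref{lem:section}, applied to the term $j=1$, gives
$\gamma\cdot\bar\kappa^v\le4g^2\,\gamma\cdot(\kappa^v-\bar\kappa^v)$. Thus
\begin{equation}\label{eq:vertex}
  \gamma\cdot\kappa^v\le(4g^2+1)\,\gamma\cdot(\kappa^v-\bar\kappa^v).
\end{equation}
This inequality also holds for $g_v\le1$, since then $\bar\kappa^v=0$ and
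$\kappa^v$ is nef. Combining \eqref{eq:split}, \eqref{eq:no-deeper} and
\eqref{eq:vertex}, we obtain
\[
  -\gamma\cdot\delta\ge\frac{\gamma\cdot\kappa}{4g^2+1}>0 . \qedhere
\]
\end{proof}

We now replace the nef class $\xi$ by a nearby ample class.

\begin{proposition}\label{prop:ample}
Let $V\subset M_g$ have dimension $n\ge2g$. Let $X\to\overline V$ be a finite
cover by a projective variety carrying a family of stable curves. Put
$Y=\PP(F|_X)$ and $N=\dim Y$, and let $D\subset Y$ be the pullback of the
boundary divisor. Then there is an ample line bundle $H$ on $Y$ such that
\begin{equation}\label{eq:negative}
  D\cdot H^{N-2}\cdot W<0\qquad\text{for every irreducible component $W$ of $D$.}
\end{equation}
\end{proposition}

\begin{proof}
The class $\xi$ is nef and relatively ample, and $\kappa$ is ample on $X$. Hence
$H_\varepsilon=\xi+\varepsilon\kappa$ is ample for every $\varepsilon>0$.

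A component of $D$ has the form $W=\PP(F|_B)$, where $B\subset X$ is a component
of the locus of singular fibers. This locus is a Cartier divisor, so
$\dim B=n-1$. A resolution of $X$ contains a prime divisor that is generically
finite over $B$. Lemma~\ref{lem:drop} and \eqref{eq:rank-bound} therefore give
\[
  r:=r(B)\le2g-2\le n-2 .
\]
Since $N=n+2g-1$, formula \eqref{eq:push} yields
\[
  D\cdot H_\varepsilon^{N-2}\cdot W
  =\sum_{j=0}^{n-2}\binom{N-2}{2g-1+j}\varepsilon^{n-2-j}
     \int_B\delta\,c_j(F)\,\kappa^{n-2-j}.
\]
The terms with $j>r$ vanish, by Proposition~\ref{prop:chern} on a resolution of
$B$. Among the remaining terms, the one with $j=r$ has the lowest order in
$\varepsilon$. Its coefficient is negative by Proposition~\ref{prop:sign}. The
sum is thus negative for small $\varepsilon>0$. There are finitely many $W$, so
we may take for $H$ a multiple of $H_\varepsilon$ with $\varepsilon$ small and
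rational.
\end{proof}

\section{Reduction to projective surfaces}\label{sec:surfaces}

The two lemmas of this section are standard. They hold over any algebraically
closed field. The first is an application of Bertini's irreducibility theorem
\cite[Th\'eor\`eme 6.3]{Jouanolou}.

\begin{lemma}\label{lem:bertini}
Let $Y$ be a projective variety of dimension $N\ge3$, with an effective Cartier
divisor $D$ and an ample line bundle $H$ satisfying \eqref{eq:negative}. Let
$\Sigma\subset Y\setminus D$ be finite, and let $Z\subset Y$ be closed, of
codimension at least two, and disjoint from $\Sigma$. Then there is an irreducible
projective surface $T\subset Y$ containing $\Sigma$ such that $T\cap Z$ is
finite, $T\not\subset D$, and $D$ has negative degree on each component of
$T\cap D$.
\end{lemma}

\begin{proof}
For large $l$, the sections of $H^{\otimes l}$ vanishing on $\Sigma$ embed
$Y\setminus\Sigma$. Let $T$ be the common zero set of $N-2$ general such
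sections. By Bertini's theorem, $T\setminus\Sigma$ is an irreducible surface and
$T\cap Z$ is finite. Every component of $T$ has dimension at least two, so $T$ is
irreducible. Bertini's theorem also shows that $T$ meets each component $W$ of
$D$ in an irreducible curve. The class of this curve is a positive multiple of
$H^{N-2}\cdot W$, so $D$ has negative degree on it.
\end{proof}

\begin{lemma}\label{lem:definite}
Let $T$ be an irreducible projective surface, and let $D$ be an effective Cartier
divisor having negative degree on each of its irreducible components. Let
$\widetilde T$ be obtained by normalizing $T$ and resolving the singular points
that lie over $D$. Then the components of the preimage of $D$ have negative
definite intersection matrix.
\end{lemma}

\begin{proof}
Write the pullback as $\widetilde D=\sum d_i\Gamma_i$, with $d_i>0$. Then
$\widetilde D\cdot\Gamma_i\le0$, with strict inequality unless $\Gamma_i$ maps to
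a point of $T$. The pullback of $D$ to the normalization has pure dimension one,
and the resolution has connected fibers. So every connected component of
$\widetilde D$ contains a curve for which the inequality is strict. For real
numbers $x_i$,
\[
  \Bigl(\sum_ix_id_i\Gamma_i\Bigr)^2
  =\sum_ix_i^2d_i\,\widetilde D\cdot\Gamma_i
   -\sum_{i<j}d_id_j(x_i-x_j)^2\,\Gamma_i\cdot\Gamma_j\le0 .
\]
Equality forces $x_i$ to be constant on each connected component, and then to be
zero.
\end{proof}

\section{Proof of the three theorems}\label{sec:proof}

\subsection{Surfaces over the complex numbers}

Let $V$ be as in Theorem~\ref{thm:complex}, and take $Y,D,H$ from
Proposition~\ref{prop:ample}. The divisor $D$ is nonempty by Diaz's theorem. Lift
the given finite subset of $V$ to $Y\setminus D$, and let $T$ be the surface
provided by Lemma~\ref{lem:bertini}.

Let $\overline S\subset\overline V$ be the image of $T$. No component of
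$T\cap D$ is contracted in $\overline M_g$, because $\delta$ has nonzero degree
on it. Thus $\overline S$ contains a curve in the boundary and also meets $M_g$.
It is therefore a surface.

A multiple of $\delta$ is an effective Cartier divisor on $\overline M_g$ whose
support is the boundary. Each component of its restriction to $\overline S$ is
the image of a component of $T\cap D$, so $\delta$ has negative degree on it.
Lemma~\ref{lem:definite} and Theorem~\ref{thm:contract} now show that the
normalization of $S=\overline S\cap M_g$ is the complement of finitely many
points in a normal compact complex surface.

Pull back a holomorphic function on $V$ to this normalization. It extends over
the missing points by normality, and it is then constant by compactness. Any two
points of $V$ lie on such a surface, so the function is constant on $V$. In
particular $V$ is neither affine nor Stein. Since the hyperelliptic locus is
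affine of dimension $2g-1$, Theorem~\ref{thm:complex} follows.\hfill$\square$

\subsection{Complete curves in large characteristic}

Suppose Theorem~\ref{thm:charp} fails for some $d$. Then there are
counterexamples $V_i$ in characteristics $p_i\to\infty$. We may assume that they
all have the same dimension $n\ge2g$.

Integral projective subvarieties of bounded degree form a bounded family over
$\ZZ$ \cite{Grothendieck}. The closures $\overline V_i$ are therefore fibers, at
$\Fbar_{p_i}$-points $t_i$, of one family of closed subschemes of $\overline M_g$
over a scheme $\mathcal T$ of finite type over $\ZZ$. Replace $\mathcal T$ by an
irreducible component of the closure of the $t_i$ that dominates
$\operatorname{Spec}\ZZ$, and keep only the $t_i$ lying in it. They are dense.
By constructibility, the geometric generic fiber is a variety of dimension $n$
that meets $M_g$.

Embed the function field of $\mathcal T$ in $\CC$, and apply
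Proposition~\ref{prop:ample} to the resulting complex variety. The data obtained
are defined over a finitely generated subring $R\subset\CC$, with
$\operatorname{Spec}R\to\mathcal T$ dominant. After localizing $R$, the following
hold on every geometric fiber:
\begin{itemize}
\item $Y$ is a projective variety that maps onto the corresponding member of the
family, with fibers of pure dimension $2g-1$;
\item $H$ is ample, and $D$ is an effective Cartier divisor supported on the
preimage of the boundary;
\item the components of $D$ are the fibers of flat models of the original
components.
\end{itemize}
Intersection numbers are constant in flat families, so \eqref{eq:negative} holds
on every geometric fiber as well. The image of $\operatorname{Spec}R$ contains a
dense open subset of $\mathcal T$. Hence some $t_i$ lifts to an
$\Fbar_{p_i}$-point of $\operatorname{Spec}R$. We work on that fiber from now on.

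Let $\Sigma\subset V_i$ be finite, and let $Z\subset V_i$ be closed, of
codimension at least two, and disjoint from $\Sigma$. We may enlarge $\Sigma$ so
that it has at least two points. Lift $\Sigma$ to $Y$. The closure $Z'$ of the
preimage of $Z$ has codimension at least two in $Y$ and avoids these lifts.
Take $T$ as in Lemma~\ref{lem:bertini}, and $\widetilde T$ as in
Lemma~\ref{lem:definite}. By Theorem~\ref{thm:contract}, the preimage of $D$ in
$\widetilde T$ contracts to finitely many points of a normal \emph{projective}
surface $T^*$.

The complement of these points is the normalization of $T\setminus D$, and only
finitely many of its points lie over $Z'$. Choose a point of $T^*$ above each
lift of a point of $\Sigma$. A general hypersurface section of high degree
through the chosen points is irreducible. It avoids the contracted points and the
points over $Z'$. Its image in $V_i$ is an irreducible complete curve that
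contains $\Sigma$ and avoids $Z$. Thus $V_i$ is not a counterexample, and
Theorem~\ref{thm:charp} is proved.\hfill$\square$

\subsection{Positivity of $\lambda_g\lambda_{g-1}$}

Let $V$ be as in Theorem~\ref{thm:positive}, and put
$e=g-2-c=\dim V-(2g-1)$. Let $X$ be a smooth projective generically finite cover
of $\overline V$ carrying a family of stable curves. Lemma~\ref{lem:full} gives
$r(X)=2g-1$. Proposition~\ref{prop:chern} and \eqref{eq:push} then give
\begin{equation}\label{eq:kappa-one}
  \int_X\lambda_g\lambda_{g-1}\kappa^e>0 .
\end{equation}

For the other monomials we use the fiber powers of \cite[Section 5]{LX}. Let
$Y_m$ be the $m$th fiber power of the family of curves over $\PP(F|_X)$. It is
irreducible, being flat over the base with irreducible generic fiber. Let
$\ell_j$ be the relative dualizing class of the $j$th factor. This class is
pulled back from $\psi_1$ on $\Mbar_{g,1}$, so it is nef. Pushing forward gives
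\[
  2\int_X\lambda_g\lambda_{g-1}\prod_j\kappa_{a_j}
  =\int_{Y_m}\xi^{4g-2}\prod_j\ell_j^{a_j+1}.
\]
By Lemma~\ref{lem:section}, replacing one factor $\ell_j$ by $\kappa/(4g(g-1))$
in a product of nef classes cannot increase the integral. Do this $a_j$ times for
each $j$. The remaining factor $\ell_j$ has degree $2g-2$ on the fibers, so
\[
  \int_X\lambda_g\lambda_{g-1}\prod_j\kappa_{a_j}
  \ge\frac{(2g-2)^m}{(4g(g-1))^e}\int_X\lambda_g\lambda_{g-1}\kappa^e .
\]
The right side is positive by \eqref{eq:kappa-one}. This proves
Theorem~\ref{thm:positive}.\hfill$\square$

\section{Further consequences and consistency checks}\label{sec:consequences}

\subsection{Complete families of prescribed gonality}

Every complete family of smooth hyperelliptic curves is isotrivial. In large
characteristic this fails as soon as the gonality is three.

\begin{corollary}\label{cor:gonality}
Let $3\le k\le(g+2)/2$. For all sufficiently large $p$, any finite set of curves
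of genus $g$ and gonality $k$ over $\Fbar_p$ occurs in a nonisotrivial family of
smooth curves over a complete irreducible curve, all of whose fibers have
gonality exactly $k$.
\end{corollary}

\begin{proof}
For $2\le k\le(g+2)/2$, the locus $M^1_{g,k}$ of curves of gonality at most $k$
is closed and defined over $\ZZ$. Over $\CC$ it is irreducible of dimension
$2g+2k-5$ \cite[Chapter XXI]{ACG}. The same then holds modulo all large primes,
with bounded degree. Apply Theorem~\ref{thm:charp} to $V=M^1_{g,k}$, avoiding the
subset $M^1_{g,k-1}$ of codimension two. A finite cover of the resulting curve
carries the family.
\end{proof}

The Satake argument does not give this for $k=3$ and $g\ge5$. Attach an elliptic
curve at a ramification point of a trigonal curve of genus $g-1$. The result is a
limit of trigonal curves. The Jacobians obtained in this way depend on $2g$
parameters, so they form a divisor in the Satake closure of $M^1_{g,3}$.

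\subsection{Affine covers and intersections}

\begin{corollary}\label{cor:cover}
A subvariety $V\subset M_g$ of dimension $n$ is not a union of fewer than
$n-2g+2$ affine open subsets.
\end{corollary}

\begin{proof}
There is nothing to prove for $n\le2g-1$. For $n\ge2g$, the variety $V$ is not
affine, by Theorem~\ref{thm:complex}. The complement of a nonempty affine open
subset is therefore nonempty, and it has pure codimension one. Apply induction to
one of its components.
\end{proof}

\begin{corollary}\label{cor:meet}
A subvariety $V\subset M_g$ of codimension $c\le g-2$ has nonzero class in
$H^{2c}(M_g,\QQ)$. Two subvarieties of codimensions $c,c'$ with $3(c+c')\le g-1$
always intersect.
\end{corollary}

\begin{proof}
If $[V]=0$, then $[\overline V]$ is a sum of Gysin images of classes on the
normalized boundary divisors \cite[Corollaire 8.2.8]{Deligne}. The class
$\lambda_g\lambda_{g-1}$ vanishes on those divisors \cite{Faber}, which
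contradicts Theorem~\ref{thm:positive}.

In degrees at most $(2g-2)/3$, the ring $H^*(M_g,\QQ)$ agrees with the polynomial
ring on the kappa classes \cite{MW,Wahl}. The product of the two nonzero classes
lies in this range, so it is nonzero. The subvarieties cannot then be disjoint.
\end{proof}

\subsection{Two checks}

Take $V=M_g$, and let $B$ be the boundary divisor with components of genera $h$
and $g-h$. Then $r(B)=2g-2$, and $c_{2g-2}(F)$ is four times the product of
$\lambda_h\lambda_{h-1}$ and $\lambda_{g-h}\lambda_{g-h-1}$ from the two factors.
This product kills all deeper strata. Against it, $\delta$ acts as
$-\psi-\psi'$, where $\psi,\psi'$ are the cotangent classes at the node. This
agrees with the sign in Proposition~\ref{prop:sign}.

Now take $V$ to be the hyperelliptic locus. Let $B$ parametrize two hyperelliptic
curves of genera $h,g-h\ge2$ joined at Weierstrass points. The computation in
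Lemma~\ref{lem:full} gives
\[
  r(B)=(2h-1)+(2(g-h)-1)=2g-2=\dim B .
\]
The hypothesis $r(B)\le\dim B-1$ of Proposition~\ref{prop:sign} fails by exactly
one. It has to fail on some boundary component, because $V$ is affine.

\section*{Disclosure of AI assistance}
\addcontentsline{toc}{section}{Disclosure of AI assistance}

This manuscript was written by an AI system. Theorems~\ref{thm:CKS} and
\ref{thm:contract}, and the nefness and ampleness statements of
Section~\ref{sec:quoted}, are quoted from the literature.
Lemmas~\ref{lem:section}, \ref{lem:bertini} and \ref{lem:definite} are standard.
Section~\ref{sec:rank} applies classical curvature and multiplication formulas.
The results of Sections~\ref{sec:drop}, \ref{sec:sign} and \ref{sec:proof}, and
their corollaries, are the contribution of this paper.

\end{document}
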